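# Sharp Markov–Bernstein–Nikolskii constants for general Newton bodies on regular compact sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ganzburg proved that the sharp Markov–Bernstein–Nikolskii constant at the centre of a cube, for polynomials with Newton polyhedra in $aV$, converges after scaling to a constant for entire functions of exponential type. He assumed that $V$ is symmetric about all coordinate hyperplanes. We prove a limit theorem for every convex body $V$ with $0\in\operatorname{int}V$, at every interior point of every regular compact set $K\subset\mathbb R^m$, for all $0<p\le\infty$ and a large class of measures. The set $K$ need not be convex or symmetric. We identify the limiting spectrum. As consequences we obtain bulk universality for multivariate Christoffel–Darboux kernels on these sets and prove Baran's conjecture on the sharp multivariate Bernstein inequality.

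## 1. Previous results

Let $V\subset\mathbb R^m$ be compact and convex, with $0\in\operatorname{int}V$. Put
$$\mathcal P_a=\operatorname{span}_{\mathbb C}\{x^\beta:\beta\in aV\cap\mathbb Z_+^m\},\qquad a>0 .$$
The unit ball of $\ell_1$ gives the usual total degree.

For an origin-symmetric convex body $\Omega$, let $B_\Omega$ be the class of entire functions such that, for every $\varepsilon>0$,
$$|f(z)|\le C_\varepsilon\exp\Big((1+\varepsilon)\sup_{\xi\in\Omega}|\xi\cdot z|\Big),\qquad z\in\mathbb C^m .$$
Here $z\cdot w=\sum z_jw_j$. For a constant-coefficient operator $D_N=\sum_{|\alpha|=N}b_\alpha D^\alpha$, set
$$E_{p,D_N}(\Omega)=\sup\{|D_Nf(0)|: f\in B_\Omega,\ \|f\|_{L_p(\mathbb R^m)}\le1\}.$$
By translation invariance, $|D_Nf(0)|$ can be replaced here by $\|D_Nf\|_{L_\infty(\mathbb R^m)}$.

The main theorem of Ganzburg [G5] assumes the *$\Pi$-condition*: $V$ is symmetric about all coordinate hyperplanes. It states that, for $0<p\le\infty$,
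$$\lim_{a\to\infty}a^{-N-m/p}\sup_{0\ne P\in\mathcal P_a}\frac{|D_NP(0)|}{\|P\|_{L_p([-1,1]^m)}}=E_{p,D_N}(V),\tag{1.1}$$
and that an extremal entire function exists.

The strongest related results that I know are the following.

* Ganzburg [G3] treats total degree at the centre of a centrally symmetric convex body. In [G6] he extends (1.1), for $N=0$ and still under the $\Pi$-condition, to the weights $\prod|x_j|^{\alpha_j}(1-x_j^2)^{\beta_j}$ with $\alpha_j\ge0$, $\beta_j\ge-1/2$.
* For $p=2$ the problem is that of Christoffel functions and bulk universality. Kroó and Lubinsky [KL] prove comparison theorems and obtain the limits on the ball and the simplex. Berman and Ortega-Cerdà [BO] ask about the microscopic kernel beyond the known examples.
* Huang [H, Theorem 1.1] (November 2026) obtains the limit at all interior points for $p=2$, total degree, and *centrally symmetric convex* $K$. His measures have the Bernstein–Markov property and a positive continuous density near the point. His proof uses the Lundin–Baran formula for the extremal function of a symmetric convex body.
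* In one variable much more is known. See Totik [T] for $p=2$ on general sets and Levin–Lubinsky [LL] for $L_p$ Christoffel functions.

## 2. New results

### Hypotheses

Let $K\subset\mathbb R^m$ be compact with nonempty interior. Write $\|P\|_K=\max_K|P|$ and $K_\delta=\{z\in\mathbb C^m:\operatorname{dist}(z,K)\le\delta\}$. We always assume that $K$ is *regular*:

**(R)** For every $\eta>0$ there is $\delta>0$ such that $\|P\|_{K_\delta}\le e^{\eta\deg P}\|P\|_K$ for all polynomials $P$.

This is the usual $L$-regularity, that is, continuity of Siciak's extremal function.

For $p<\infty$, let $\mu$ be a finite positive Borel measure on $K$ with the *Bernstein–Markov property*:

**(BM)** For every $\eta>0$ there is $C$ such that $\|P\|_K\le Ce^{\eta\deg P}\|P\|_{L_p(\mu)}$ for all polynomials $P$.

For example, both conditions hold if $K$ is a finite union of convex bodies or the closure of a bounded Lipschitz domain, and $\mu\ge w\,dx$ on $K$ with $w^{-s}\in L_1(K)$ for some $s>0$. Indeed, such a $K$ is a union of congruent copies of one parallelepiped. On each copy one applies the one-variable Bernstein–Walsh and Nikolskii inequalities and Hölder's inequality.

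Let $W\ge0$ be positively homogeneous of degree $\gamma$ on $\mathbb R^m$, with $W$ and $W^{-s}$ locally integrable for some $s>0$. In particular $\gamma>-m$. We say that $\mu$ has *local weight $W$* at $x_0\in\operatorname{int}K$ if

1. $\mu\ge cW(x-x_0)\,dx$ near $x_0$ for some $c>0$;
2. the measures $S\mapsto a^{m+\gamma}\mu(x_0+S/a)$ converge vaguely to $W\,dt$ as $a\to\infty$.

The basic case is $d\mu=w\,dx$ near $x_0$ with $w$ positive and continuous. Then $W\equiv w(x_0)$ and $\gamma=0$. Singularities such as $\prod|t_j|^{\alpha_j}$ with $\alpha_j>-1$ are also allowed.

For $p=\infty$ no measure is involved. We read $\|P\|_{L_\infty(\mu)}$ as $\|P\|_K$ and $\|f\|_{L_\infty(W)}$ as $\sup_{\mathbb R^m}|f|$, and we put $\gamma=0$.

### The local spectrum

For $x\in\operatorname{int}K$ and $y\in\mathbb R^m$, write $\partial_y=y\cdot\nabla$ and define
$$h_x(y)=\sup\Big\{\frac{|\partial_yP(x)|}{a}: a>0,\ P\in\mathcal P_a,\ \|P\|_K\le1\Big\}.\tag{2.1}$$
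This is a norm in $y$, by (3.2) below. It is therefore the support function of the origin-symmetric convex body
$$\Omega(x)=\{\xi\in\mathbb R^m:\xi\cdot y\le h_x(y)\text{ for all }y\in\mathbb R^m\}.$$
This body depends on $K$, $V$ and $x$, but not on $p$ or $\mu$.

**Theorem 1.** *Let $K$ be regular, $x_0\in\operatorname{int}K$ and $0<p\le\infty$. If $p<\infty$, assume that $\mu$ satisfies (BM) and has local weight $W$ at $x_0$. Let $\Lambda$ be a linear functional on entire functions, continuous for locally uniform convergence. Define*
$$\mathcal M_a(x_0)=\sup\big\{|\Lambda(P(x_0+\cdot/a))|: P\in\mathcal P_a,\ a^{(m+\gamma)/p}\|P\|_{L_p(\mu)}\le1\big\},$$
$$\mathcal E(x_0)=\sup\big\{|\Lambda f|: f\in B_{\Omega(x_0)},\ \|f\|_{L_p(W)}\le1\big\}.$$
*Then $\mathcal E(x_0)$ is finite and attained, and*
$$\lim_{a\to\infty}\mathcal M_a(x_0)=\mathcal E(x_0).$$
*If $\mu$ has a positive continuous density on an open set $U\subset K$, the convergence is uniform on compact subsets of $U$. For $p=\infty$ it is uniform on compact subsets of $\operatorname{int}K$.*

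In particular, take $\Lambda f=D_Nf(0)$ and a density $w$ that is positive and continuous near $x$. Then
$$\lim_{a\to\infty}a^{-N-m/p}\sup_{0\neq P\in\mathcal P_a}\frac{|D_NP(x)|}{\|P\|_{L_p(\mu)}}=w(x)^{-1/p}E_{p,D_N}(\Omega(x)).\tag{2.2}$$

The next theorem identifies $\Omega(x)$ through the extremal function
$$g(z)=\sup\{a^{-1}\log|P(z)|:a>0,\ P\in\mathcal P_a,\ \|P\|_K\le1\}.$$
For total degree, $g$ is the Siciak–Zaharjuta function of $K$.

**Theorem 2.** *Let $K$ be regular. Then $\Omega(x)$ depends continuously on $x\in\operatorname{int}K$. For every such $x$ and every $y\in\mathbb R^m$, the following limit exists and*
$$\lim_{t\to0+}\frac{g(x+ity)}t=h_x(y)=\sup\frac{|\partial_yP(x)|}{a\sqrt{1-P(x)^2}}.\tag{2.3}$$
*The supremum is over $a>0$ and real $P\in\mathcal P_a$ with $\|P\|_K\le1$ and $|P(x)|<1$.*

For total degree, Baran [Ba] showed that the supremum is at most the lower limit on the left. Equality was known for symmetric convex bodies, and he conjectured it for all convex bodies (see the end of [BLMR]). To my knowledge this conjecture has remained open. Theorem 2 proves it for all regular compact sets.

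For total degree on any convex body, [BLMR] computes the limit in (2.3). Consequently $1/h_x(y)$ is the largest $b$ for which some ellipse $\theta\mapsto x+v(\cos\theta-1)+by\sin\theta$, with $v\in\mathbb R^m$, lies in $K$. If $K=-K$ and $K^*$ is its polar, this gives
$$\Omega(x)=\operatorname{conv}\Big\{\frac{\ell}{\sqrt{1-(\ell\cdot x)^2}}:\ell\in K^*\Big\}.$$
Thus Theorem 1 contains the limit theorems of [G3] and [H] quoted above.

In the original setting of [G5], the limit is explicit for every $V$.

**Corollary 3.** *Let*
$$V_\Pi=\{\xi\in\mathbb R^m:[0,|\xi_1|]\times\dots\times[0,|\xi_m|]\subset V\}.$$
*For $K=[-1,1]^m$ we have $\Omega(0)=V_\Pi$. Hence the limit in (1.1) always exists and equals $E_{p,D_N}(V_\Pi)$. For origin-symmetric $V$, formula (1.1) holds for all $p$ and $D_N$ if and only if $V$ satisfies the $\Pi$-condition.*

For example, the hexagon $V=\{|t_1|\le1,\ |t_2|\le1,\ |t_1-t_2|\le\frac12\}$ has $V_\Pi=[-\frac12,\frac12]^2$.

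**Corollary 4 (bulk universality).** *Let $K$ be regular and let $\mu$ satisfy (BM) with $p=2$. Put $\mathsf K_a(z,z')=\sum_j p_j(z)p_j(z')$, where $(p_j)$ is a real orthonormal basis of $\mathcal P_a$ in $L_2(\mu)$. Suppose $d\mu=w\,dx$ on an open set $U\subset K$, with $w$ positive and continuous. Then*
$$a^{-m}\,\mathsf K_a\Big(x+\frac ua,x+\frac va\Big)\longrightarrow\frac1{(2\pi)^mw(x)}\int_{\Omega(x)}e^{i\xi\cdot(u-v)}\,d\xi,\tag{2.4}$$
*locally uniformly in $(x,u,v)\in U\times\mathbb C^m\times\mathbb C^m$.*

*If only $\mu\ge c\,dx$ on $U$ for some $c>0$, then (2.4) holds for almost every $x\in U$, with $w$ the density of the absolutely continuous part of $\mu$.*

This removes both symmetry and convexity from Huang's theorem, and it allows every $V$. Section 5 shows that (R) cannot be omitted from Theorem 1. Boundary points and rates of convergence are not treated here.

### Method and credit

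The compactness and approximation scheme follows [LL], [G5] and [H]. Huang builds plane waves from Chebyshev polynomials of linear forms. We use Chebyshev polynomials of arbitrary polynomials, in the spirit of Totik's polynomial inverse images [T]. Localization by fast decreasing polynomials is standard (see [KL]). Its use in iterating a first-order Bernstein inequality is familiar in one variable (see [KNT]).

The main new step is Proposition 6. It shows that the first-order constant (2.1) controls the complex growth of polynomials near $x$. Upper and lower bounds therefore match without any formula for $g$.

## 3. The norm $h_x$ and the proof of Theorem 2

Let $d=\operatorname{diam}K$, and let $B(x,r)$ denote a closed real ball. Choose $\kappa\ge1$ so that $V$ lies between the $\ell_1$-balls of radii $1/\kappa$ and $\kappa$. The spaces $\mathcal P_a$ increase with $a$ and are closed under conjugation of coefficients. Moreover,
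$$\mathcal P_a\mathcal P_b\subset\mathcal P_{a+b},\qquad \partial_y\mathcal P_a\subset\mathcal P_{a+\kappa},\qquad \{\deg P\le a/\kappa\}\subset\mathcal P_a\subset\{\deg P\le\kappa a\}.\tag{3.1}$$
They need not be translation invariant.

Linear polynomials and Bernstein's inequality on a segment give
$$\frac{|y|}{\kappa d}\le h_x(y)\le\frac{\kappa|y|}{\operatorname{dist}(x,\partial K)}.\tag{3.2}$$
Apply the Bernstein–Walsh inequality in each variable on a cube inside $K$. This gives $A>0$ such that
$$\|P\|_{K_2}\le e^{Aa}\|P\|_K,\qquad P\in\mathcal P_a.\tag{3.3}$$

Let $T_n$ and $U_n$ be the Chebyshev polynomials of the first and second kind. We make two observations about (2.1).

First, real polynomials suffice: multiply $P$ by a unimodular constant and take real parts of the coefficients.

Second, **the supremum is unchanged if $a$ is restricted to $a\ge a_0$**, for any $a_0$. To see this, replace a real $P\in\mathcal P_a$ by $T_n(P)\in\mathcal P_{na}$. It suffices to know that, for each $u\in[-1,1]$, we have $|T_n'(u)|\ge n$ for infinitely many $n$. This is clear for $u=\pm1$. Otherwise write $u=\cos\theta$, so that $T_n'(u)=n\sin n\theta/\sin\theta$. The claim follows by periodicity if $\theta/\pi$ is rational, and by density if it is irrational.

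For $x\in K$ put
$$G_x(z)=1-\frac{(z-x)\cdot(z-x)}{d^2}.$$
Then $G_x\in\mathcal P_{2\kappa}$ and $0\le G_x\le1$ on $K$. Also $G_x(x)=1$, $\nabla G_x(x)=0$, and $G_x(x+iy)\ge1$ for real $y$.

**Lemma 5.** *As $x\to x_0\in\operatorname{int}K$, we have $h_x(y)/h_{x_0}(y)\to1$ uniformly in $y\ne0$.*

*Proof.* By (3.2), the norms $h_x$ with $x$ near $x_0$ are equicontinuous and bounded below on the unit sphere. So it suffices to treat a fixed unit vector $y$. The function $x\mapsto h_x(y)$ is a supremum of continuous functions, hence lower semicontinuous. We prove upper semicontinuity.

Fix $\varepsilon>0$, choose $r>0$ with $B(x_0,2r)\subset K$, and put $c=r^2/d^2$. By (R) and (3.1), there is $0<\delta<\min(r,1/2)$ such that
$$\delta^\varepsilon\le e^{-A-1},\qquad \|P\|_{K_\delta}\le e^{c\varepsilon a}\|P\|_K\quad(P\in\mathcal P_a,\ a>0).$$
Let $v\in\mathbb R^m$ with $|v|\le\delta$, and let $P\in\mathcal P_a$ with $\|P\|_K\le1$. Put $n=\lceil\varepsilon a\rceil$ and define the truncated translate
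$$R=\sum_{k=0}^n\frac{\partial_v^kP}{k!}\in\mathcal P_{a+\kappa n}.$$
By (3.3) and Cauchy's estimate, $|\partial_v^kP|/k!\le e^{Aa}\delta^k$ on $K_1$. Hence
$$|P(z+v)-R(z)|\le e^{Aa}\delta^n\le e^{-a},\qquad z\in K_1.$$
Another application of Cauchy's estimate gives $|\partial_yP(x_0+v)-\partial_yR(x_0)|\le e^{-a}$.

We have $G_{x_0}(u)^n|P(u+v)|\le1$ for all $u\in K$. If $u\in B(x_0,r)$, this holds because $u+v\in K$. For other $u\in K$, the product is at most $e^{-cn}e^{c\varepsilon a}\le1$.

Thus $G_{x_0}^nR\in\mathcal P_{a+3\kappa n}$ has norm at most $1+e^{-a}$ on $K$. It has the same gradient as $R$ at $x_0$. By (2.1),
$$|\partial_yP(x_0+v)|\le(a+3\kappa n)(1+e^{-a})h_{x_0}(y)+e^{-a}.$$
Divide by $a$, take the supremum over $P$ and $a\ge a_0$, and let $a_0\to\infty$. We obtain $h_{x_0+v}(y)\le(1+3\kappa\varepsilon)h_{x_0}(y)$. ∎

**Proposition 6 (sharp local Bernstein–Walsh inequality).** *Let $x_0\in\operatorname{int}K$ and $\lambda>1$. There is $\delta>0$ such that*
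$$|P(x+iy)|\le\|P\|_K\exp\big(\lambda a\,h_{x_0}(y)\big)$$
*for all $a>0$, all $P\in\mathcal P_a$, and all real $x,y$ with $|x-x_0|\le\delta$ and $|y|\le\delta$.*

*Proof.* Choose $\varepsilon>0$ with $(1+\varepsilon)^2(1+2\kappa\varepsilon)\le\lambda$. By Lemma 5, choose $r>0$ such that $B(x_0,2r)\subset\operatorname{int}K$ and $h_u\le(1+\varepsilon)h_{x_0}$ for all $u\in B(x_0,2r)$. Put $c=r^2/d^2$ and $F=K\setminus B(x_0,2r)$.

For $x\in B(x_0,r)$ we have $0\le G_x\le1-c<e^{-c}$ on $F$. By uniform continuity and (R), there is $\sigma>0$, independent of $x$, such that
$$|G_x|\le e^{-c}\ \text{ on }F_\sigma,\qquad \|P\|_{K_\sigma}\le e^{c\varepsilon a}\|P\|_K\quad(P\in\mathcal P_a,\ a>0).$$
Here $F_\sigma$ is the complex $\sigma$-neighbourhood of $F$.

Let $P\in\mathcal P_a$ with $\|P\|_K=1$, and put
$$n=\lceil\varepsilon a\rceil,\qquad b=a+2\kappa n,\qquad Q=G_x^nP\in\mathcal P_b.$$
Then $|Q|\le1$ on $K\cup F_\sigma$.

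For a unit vector $y$, put $H=(1+\varepsilon)h_{x_0}(y)$. Fix a constant $L\ge1/\sigma$ such that $L\ge\kappa H$ for all unit $y$. We claim that
$$\|\partial_y^kQ\|_K\le\prod_{j=1}^k(Hb+Lj),\qquad k\ge0.\tag{3.4}$$
The case $k=0$ is clear. On $F$, Cauchy's estimate gives $|\partial_y^kQ|\le k!\,\sigma^{-k}\le k!\,L^k$, which is at most the right side of (3.4). On $B(x_0,2r)$, apply (2.1) to $\partial_y^{k-1}Q\in\mathcal P_{b+\kappa k}$ to get
$$|\partial_y^kQ|\le H(b+\kappa k)\|\partial_y^{k-1}Q\|_K\le(Hb+Lk)\|\partial_y^{k-1}Q\|_K.$$
This proves (3.4) by induction.

For $0\le t<1/L$, Taylor's formula and the binomial series now give
$$|P(x+ity)|\le|Q(x+ity)|\le\sum_{k\ge0}\frac{t^k}{k!}\prod_{j=1}^k(Hb+Lj)=(1-Lt)^{-1-Hb/L}.$$
The constants $H$ and $L$ do not depend on $P$ or $a$. Apply this estimate to $P^l\in\mathcal P_{la}$, take $l$-th roots, and let $l\to\infty$. The result is
$$\log|P(x+ity)|\le(1+2\kappa\varepsilon)\,aH\cdot\frac1L\log\frac1{1-Lt}.$$
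The last factor is at most $(1+\varepsilon)t$ for $0\le t\le t_0(L,\varepsilon)$. Take $\delta=\min(r,t_0)$. ∎

**Proof of Theorem 2.** Continuity of $\Omega(x)$ is Lemma 5. Proposition 6 gives
$$\limsup_{t\to0+}\frac{g(x+ity)}t\le h_x(y).$$
Since real polynomials of norm less than $1$ suffice in (2.1), $h_x(y)$ is at most the supremum in (2.3).

It remains to prove Baran's inequality in our setting. Let $P\in\mathcal P_a$ be as in that supremum. The function $\theta=\arccos P$ is holomorphic near $x$ and real at real points. The polynomial $T_n(P)\in\mathcal P_{na}$ has norm at most $1$ on $K$, and near $x$
$$|T_n(P)|=|\cos n\theta|\ge\sinh(n|\operatorname{Im}\theta|).$$
Letting $n\to\infty$, and using $g\ge0$, we get $g\ge|\operatorname{Im}\theta|/a$ near $x$. Hence
$$\liminf_{t\to0+}\frac{g(x+ity)}t\ge\frac{|\partial_y\theta(x)|}{a}=\frac{|\partial_yP(x)|}{a\sqrt{1-P(x)^2}}.$$
The three inequalities together prove (2.3). ∎

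## 4. Proof of Theorem 1

### 4.1. Preliminaries

Let $a$ run through a sequence tending to infinity. All statements below concern large $a$. In the situations where uniform convergence is claimed, let $x_a\to x_0$ be arbitrary. Otherwise put $x_a=x_0$. We shall prove
$$\mathcal M_a(x_a)\to\mathcal E(x_0).\tag{4.1}$$
Convergence along all such sequences implies, in the usual way, continuity of $\mathcal E$ and uniform convergence on compact sets.

Write $\Omega=\Omega(x_0)$, $h=h_{x_0}$ and $\|f\|=\|f\|_{L_p(W)}$. To a polynomial $P_a$ we associate
$$f_a(z)=P_a(x_a+z/a).$$
For $p<\infty$, put $\nu_a(S)=a^{m+\gamma}\mu(x_a+S/a)$ and $\|f\|_a=\|f\|_{L_p(\nu_a)}$. For $p=\infty$, let $\|f\|_a$ be the supremum of $|f|$ on $a(K-x_a)$. In both cases
$$\|f_a\|_a=a^{(m+\gamma)/p}\|P_a\|_{L_p(\mu)}.$$

There are constants $r,c,C>0$ such that $B(x_a,3r)\subset K$ and, for $p<\infty$,
$$\nu_a\to W\,dt\ \text{vaguely},\qquad \nu_a\ge cW\,dt\ \text{on }B(0,3ra),\qquad \nu_a(B(0,R))\le CR^{m+\gamma}\ \ (R>0).\tag{4.2}$$
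The last bound says that $\mu(B(x_a,\rho))\le C\rho^{m+\gamma}$. For small $\rho$ it follows from condition 2 in the definition of a local weight, or from local boundedness of the density when the centres move. For other $\rho$ it follows from finiteness of $\mu$.

If $p=\infty$, put $J=1$. If $p<\infty$, put $q=ps/(1+s)$ and choose an integer $J\ge1$ so large that
$$Jp>m+\gamma,\qquad \int_{\mathbb R^m}W(t)^{-s}(1+|t|)^{-Jps}\,dt<\infty.$$
This is possible by homogeneity. Hölder's inequality and the bound $1+|t|\le(1+|\tau|)(1+|t-\tau|)$ give
$$\int_S\frac{|f(t)|^q\,dt}{(1+|t-\tau|)^{Jq}}\le C(1+|\tau|)^{Jq}\Big(\int_S|f|^pW\,dt\Big)^{q/p}\tag{4.3}$$
for every measurable $S\subset\mathbb R^m$ and every $\tau\in\mathbb R^m$.

We use three standard facts, where $0<q<\infty$.

* **(N1)** A polynomial $Q$ of degree at most $n$, $n\ge1$, satisfies $|Q(x)|^q\le C(m,q,r)\,n^m\int_{B(x,r)}|Q|^q$ [G5, Lemma 2.9].
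* **(N2)** If $\Omega'$ is an origin-symmetric convex body and $f\in B_{\Omega'}\cap L_q(\mathbb R^m)$, then $\|f\|_{L_\infty}\le C(\Omega',q)\|f\|_{L_q}$ ([NW]; see [G5, Lemma 2.1]).
* **(PW)** The class $B_{\Omega'}\cap L_2(\mathbb R^m)$ consists of the functions $\int_{\Omega'}\psi(\xi)e^{i\xi\cdot z}d\xi$ with $\psi\in L_2(\Omega')$ [SW, Ch. III, Theorem 4.9].

### 4.2. Localizing polynomials

For odd $n$, the function $s_n(v)=\sin(n\arcsin v)/(nv)$ is a polynomial of degree $n-1$. On $[-1,1]$ it satisfies $|s_n(v)|\le\min\{1,1/(n|v|)\}$. For real $v$ we have $s_n(iv)\ge1$, because $\sinh n\theta\ge n\sinh\theta$ for $\theta\ge0$.

Given $0<\varepsilon<1$, let $n$ be the least odd integer with $n\ge\varepsilon da$. Put
$$\Phi_a(u)=\Big(1-\frac{u\cdot u}{d^2}\Big)^n\prod_{j=1}^ms_n(u_j/d)^J,\qquad \varphi_\varepsilon(z)=\prod_{j=1}^m\Big(\frac{\sin\varepsilon z_j}{\varepsilon z_j}\Big)^J.$$
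By (3.1), for large $a$ every translate of $\Phi_a$ lies in $\mathcal P_{C_0\varepsilon a}$. Here $C_0=2\kappa d(2+mJ)$ does not depend on $\varepsilon$. Directly from the definition,
$$|\Phi_a(u)|\le C_\varepsilon(1+a|u|)^{-J}e^{-\varepsilon a|u|^2/d}\qquad(u\in\mathbb R^m,\ |u|\le d),\tag{4.4}$$
$$\Phi_a(iy)\ge1\qquad(y\in\mathbb R^m),\tag{4.5}$$
$$\Phi_a(z/a)\to\varphi_\varepsilon(z)\qquad\text{locally uniformly in }\mathbb C^m.\tag{4.6}$$
On $\mathbb R^m$ we also have $|\varphi_\varepsilon(t)|\le\min\{1,C_\varepsilon(1+|t|)^{-J}\}$.

### 4.3. Compactness

**Lemma 7.** *Suppose $P_a\in\mathcal P_a$ and $\|f_a\|_a\le1$. Then a subsequence of $(f_a)$ converges locally uniformly in $\mathbb C^m$ to a function $f\in B_\Omega$ with $\|f\|\le1$.*

*Proof.* Fix $\varepsilon\in(0,1)$ and $R>0$. For $\tau\in B(0,R)$, put $u_a=x_a+\tau/a$ and
$$Q_a(u)=P_a(u)\Phi_a(u-u_a)\in\mathcal P_{(1+C_0\varepsilon)a}.$$
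We claim that, for $a\ge a_0(\varepsilon,R)$,
$$\|Q_a\|_K\le C_\varepsilon(1+|\tau|)^J,\tag{4.7}$$
with $C_\varepsilon$ independent of $R$, $\tau$, $a$ and $P_a$.

For $p=\infty$ this follows from (4.4). Let $p<\infty$. By (4.4), (4.3) and (4.2),
$$a^m\int_{B(x_a,3r)}|Q_a|^q\le C_\varepsilon\int_{B(0,3ra)}\frac{|f_a(t)|^q\,dt}{(1+|t-\tau|)^{Jq}}\le C_\varepsilon'(1+|\tau|)^{Jq}.$$
So (N1) proves the bound (4.7) on $B(x_a,2r)$.

On the rest of $K$ we have $|u-u_a|\ge r$ for large $a$, so $|\Phi_a(u-u_a)|\le C_\varepsilon e^{-\varepsilon ar^2/d}$. Since $\|P_a\|_{L_p(\mu)}\le1$, (BM) gives $\|P_a\|_K\le C_\varepsilon e^{\varepsilon ar^2/d}$. This proves (4.7).

Apply Proposition 6, with $\lambda=1+\varepsilon$, to $Q_a$ at the point $u_a+iy/a$. By (4.5),
$$|f_a(\tau+iy)|\le C_\varepsilon(1+|\tau|)^J\exp\big((1+\varepsilon)(1+C_0\varepsilon)h(y)\big)\tag{4.8}$$
for $|\tau|,|y|\le R$ and $a\ge a_1(\varepsilon,R)$.

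Montel's theorem gives a locally uniformly convergent subsequence. Its limit $f$ satisfies (4.8) on all of $\mathbb C^m$, for every $\varepsilon$. The function $z\mapsto\sup_{\xi\in\Omega}|\xi\cdot z|$ is a norm on $\mathbb C^m$ and dominates $h(\operatorname{Im}z)$. Therefore $f\in B_\Omega$.

If $p<\infty$, then for every continuous compactly supported $\chi$ with $0\le\chi\le1$,
$$\int\chi|f|^pW\,dt=\lim\int\chi|f_a|^p\,d\nu_a\le1.$$
Thus $\|f\|\le1$. For $p=\infty$ the same conclusion holds because every real point eventually lies in $a(K-x_a)$. ∎

### 4.4. Polynomial plane waves

**Lemma 8.** *Let $\ell>0$ and $\xi\in\operatorname{int}(\ell\Omega)$. There are $e_a\in\mathcal P_{\ell a}$, uniformly bounded on $K$, such that $e_a(x_a+z/a)\to e^{i\xi\cdot z}$ locally uniformly in $\mathbb C^m$.*

*Proof.* For $b>0$ and a real $P\in\mathcal P_b$ with $\|P\|_K<1$, put
$$\xi_{P,b}=\frac{\nabla P(x_0)}{b\sqrt{1-P(x_0)^2}}.$$
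We first construct $e_a$ for the frequency $\ell\xi_{P,b}$.

Let $\theta=\arccos P$. This function is holomorphic near $x_0$, and $\nabla\theta(x_0)=-b\,\xi_{P,b}$. With $n=\lfloor\ell a/b\rfloor$, define
$$e_a=e^{in\theta(x_a)}\big(T_n(P)-i\sin\theta(x_0)\,U_{n-1}(P)\big)\in\mathcal P_{\ell a}.$$
On $K$ we have $|e_a|\le1+(1-\|P\|_K^2)^{-1/2}$.

Near $x_0$ we have $T_n(P)=\cos n\theta$ and $U_{n-1}(P)=\sin n\theta/\sin\theta$. Uniformly for bounded $z$,
$$n\theta(x_a+z/a)=n\theta(x_a)-\ell\,\xi_{P,b}\cdot z+o(1),\qquad \frac{\sin\theta(x_0)}{\sin\theta(x_a+z/a)}\to1.$$
Since $\theta(x_a)$ is real, $\sin(n\theta(x_a+z/a))$ stays bounded. Hence
$$e_a(x_a+z/a)=e^{in\theta(x_a)-in\theta(x_a+z/a)}+o(1)\to e^{i\ell\xi_{P,b}\cdot z}.$$

The set of all vectors $\xi_{P,b}$ is symmetric about $0$. By (2.1), its support function is at least $h$. Its closed convex hull therefore contains $\Omega$, so its convex hull contains $\operatorname{int}\Omega$.

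Thus any $\xi\in\operatorname{int}(\ell\Omega)$ is a finite sum $\sum\ell_j\xi_{P_j,b_j}$ with $\ell_j>0$ and $\sum\ell_j=\ell$. The product of the corresponding polynomials has the required properties. ∎

### 4.5. The lower bound

**Lemma 9.** *Suppose $\mathcal M_a(x_a)\to\mathcal M_*<\infty$. Then every $f\in B_\Omega$ with $\|f\|<\infty$ satisfies*
$$|\Lambda f|\le\mathcal M_*\|f\|.\tag{4.9}$$

*Proof. Step 1.* Suppose $f=\varphi_\varepsilon S$, where $S(z)=\sum c_je^{i\xi_j\cdot z}$ is a finite sum with $\xi_j\in\operatorname{int}(\ell\Omega)$, and $\ell+C_0\varepsilon\le1$. Take $e_{a,j}$ from Lemma 8 and put
$$P_a(u)=\Phi_a(u-x_a)\sum_jc_je_{a,j}(u)\in\mathcal P_a.$$
By (4.6), $f_a\to f$ locally uniformly in $\mathbb C^m$. By (4.4), $|f_a(t)|\le C(1+|t|)^{-J}$ on $a(K-x_a)$, with $C$ independent of $a$.

For $p<\infty$, summing the last bound of (4.2) over dyadic shells gives
$$\int_{|t|>R}|f_a|^p\,d\nu_a\le CR^{m+\gamma-Jp}.$$
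This tends to zero as $R\to\infty$, uniformly in $a$. Vague convergence now gives $\|f_a\|_a\to\|f\|$. For $p=\infty$ the same follows directly from the decay bound. Passing to the limit in $|\Lambda f_a|\le\mathcal M_a(x_a)\|f_a\|_a$ proves (4.9) for such $f$.

*Step 2.* Let $f\in B_\Omega$ be arbitrary with $\|f\|<\infty$. Then
$$|f(\tau)|\le C(1+|\tau|)^J,\qquad\tau\in\mathbb R^m.$$
This is trivial for $p=\infty$. For $p<\infty$, apply (N2) to $f(z)\varphi_1(z-\tau)$, whose exponential type does not depend on $\tau$, and use (4.3).

Fix $0<\lambda<\lambda'<\ell<1$. For all sufficiently small $\varepsilon$ we have $\ell+C_0\varepsilon\le1$, and
$$F(z)=f(\lambda z)\varphi_\varepsilon(z)^{m+2}$$
belongs to $B_{\lambda'\Omega}\cap L_2(\mathbb R^m)$. By (PW), $F(z)=\int_{\lambda'\Omega}\psi(\xi)e^{i\xi\cdot z}d\xi$ with $\psi$ integrable.

Partition $\lambda'\Omega$ into finitely many measurable sets $A_j$ of diameter at most $1/k$. Choose $\xi_j\in A_j$ and put
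$$S_k(z)=\sum_j\Big(\int_{A_j}\psi\Big)e^{i\xi_j\cdot z}.$$
Then $S_k\to F$ locally uniformly in $\mathbb C^m$, and $|S_k|\le\|\psi\|_{L_1}$ on $\mathbb R^m$. The decay of $\varphi_\varepsilon$ gives $\|\varphi_\varepsilon S_k\|\to\|\varphi_\varepsilon F\|$, also when $p=\infty$.

Apply Step 1 to $\varphi_\varepsilon S_k$ and let $k\to\infty$:
$$|\Lambda(\varphi_\varepsilon F)|\le\mathcal M_*\|\varphi_\varepsilon F\|\le\mathcal M_*\|f(\lambda\,\cdot)\|=\mathcal M_*\lambda^{-(m+\gamma)/p}\|f\|.$$
Let $\varepsilon\to0$ and then $\lambda\to1$. Continuity of $\Lambda$ gives (4.9). ∎

### 4.6. Conclusion

The space $\mathcal P_a$ is finite dimensional, so there is $P_a\in\mathcal P_a$ with $\|f_a\|_a\le1$ and $|\Lambda f_a|=\mathcal M_a(x_a)$. By Lemma 7, every subsequence has a further subsequence along which $f_a\to f_0\in B_\Omega$, with $\|f_0\|\le1$. Along it,
$$\mathcal M_a(x_a)\to|\Lambda f_0|\le\mathcal E(x_0).$$
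Lemma 9, applied along the same subsequence, gives $\mathcal E(x_0)\le|\Lambda f_0|$. Thus $\mathcal E(x_0)=|\Lambda f_0|$ is finite and attained, and (4.1) holds. Theorem 1 is proved. ∎

## 5. The corollaries and the role of regularity

**Proof of Corollary 3.** Let $K=[-1,1]^m$ and put $H_V(y)=\max_{v\in V}v\cdot y$.

*The inclusion $\Omega(0)\subset V_\Pi$.* For $y\in\mathbb R^m$, put $y_j^+=\max(y_j,0)$. Let $P\in\mathcal P_a$ with $\|P\|_K\le1$. The exponential sum
$$\phi(t)=P\big(\sin(y_1^+t),\dots,\sin(y_m^+t)\big)$$
is bounded by $1$ on $\mathbb R$.

A monomial $x^\beta$ contributes to $\phi$ only if $\beta_j=0$ whenever $y_j\le0$. Its frequencies then have modulus at most $\beta\cdot y^+=\beta\cdot y\le aH_V(y)$. Bernstein's inequality for bounded functions of exponential type gives
$$|\partial_{y^+}P(0)|=|\phi'(0)|\le aH_V(y).$$
Hence $h_0(y^+)\le H_V(y)$.

If $\xi\in\Omega(0)$ has nonnegative coordinates, then $\xi\cdot y\le\xi\cdot y^+\le H_V(y)$ for all $y$. So $\xi\in V$.

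Both $K$ and $\mathcal P_a$ are invariant under coordinate reflections, hence so is the convex set $\Omega(0)$. For any $\xi\in\Omega(0)$, the box $\prod[0,|\xi_j|]$ therefore lies in $\Omega(0)\cap\mathbb R_+^m\subset V$. Thus $\xi\in V_\Pi$.

*The inclusion $V_\Pi\subset\Omega(0)$.* For even $n\ge0$, the formula
$$q_n(\sin\theta)=\cos n\theta+i\cos\theta\sin n\theta$$
defines a polynomial of degree at most $n+1$. It satisfies $|q_n|\le1$ on $[-1,1]$, $q_n(0)=1$ and $q_n'(0)=in$.

Let $\xi\in V_\Pi$, and write $\xi_j=\sigma_j|\xi_j|$ with $\sigma_j=\pm1$. Let $n_j$ be the largest even integer not exceeding $a|\xi_j|$, and put $P(x)=\prod_jq_{n_j}(\sigma_jx_j)$.

Every exponent of $P$ is a point of $\prod[0,a|\xi_j|]\subset aV$ plus a vector in $\{0,1\}^m$. So $P\in\mathcal P_{a+\kappa m}$. Also $\|P\|_K\le1$, and $\nabla P(0)/a\to i\xi$ as $a\to\infty$. Hence $h_0(y)\ge|\xi\cdot y|$ for all $y$, which means $\xi\in\Omega(0)$.

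The limit formula now follows from (2.2). For the last assertion, note that $V=V_\Pi$ exactly when $V$ satisfies the $\Pi$-condition. For an origin-symmetric convex body $\Omega'$, Bernstein's inequality and the functions $e^{i\xi\cdot z}$ give $E_{\infty,\partial_y}(\Omega')=\max_{\xi\in\Omega'}\xi\cdot y$. So (1.1) for $p=\infty$ and all operators $\partial_y$ already forces $V=V_\Pi$. ∎

**Proof of Corollary 4.** Let $x_a\to x_0\in U$, and put
$$k_a(u,v)=a^{-m}\mathsf K_a(x_a+u/a,x_a+v/a).$$
Let $k(u,v)$ be the right side of (2.4) at $x_0$. By (PW), at real arguments $k$ is the reproducing kernel of $B_{\Omega(x_0)}\cap L_2(w(x_0)\,dt)$. Both $k_a$ and $k$ are real and symmetric at real arguments.

For real $u,v$, take $\Lambda f=f(u)\pm f(v)$. After squaring, (4.1) reads
$$k_a(u,u)+k_a(v,v)\pm2k_a(u,v)\longrightarrow k(u,u)+k(v,v)\pm2k(u,v).$$
Subtracting the two relations gives $k_a(u,v)\to k(u,v)$.

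For complex $z$, the number $k_a(z,\bar z)$ is the maximum of $|f_a(z)|^2$ over $\|f_a\|_a\le1$. By (4.8) and the Cauchy–Schwarz inequality, the functions $k_a$ are locally uniformly bounded on $\mathbb C^{2m}$. Montel's theorem and the identity theorem give locally uniform convergence there. Since $x_a\to x_0$ was arbitrary, the convergence is also locally uniform in the centre.

If only $\mu\ge c\,dx$ on $U$, Lebesgue's differentiation theorem shows that $\mu$ has the constant local weight $w(x_0)$ at almost every $x_0\in U$. At these points the same proof applies with $x_a=x_0$. ∎

**Regularity cannot be omitted.** Take $m=2$, $p=\infty$, $V=[-1,1]^2$, $x_0=0$, and
$$K=[-1,1]^2\cup\big([-2,2]\times\{0\}\big).$$
Bernstein's inequality on the coordinate axes gives $h_0((1,0))\le1/2$ and $h_0((0,1))\le1$. Hence $E_{\infty,\partial_1\partial_2}(\Omega(0))\le1/2$.

For odd $n$, however, the polynomial $T_n(x_1)T_n(x_2)\in\mathcal P_n$ vanishes on the added segment. It has norm $1$ on $K$, and its mixed derivative at $0$ equals $n^2$. Thus the conclusion of Theorem 1 fails for this $K$.
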